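\documentclass[10pt,a4paper]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cper}{c_{\mathrm{per}}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Persistence of closed characteristics]{Persistence of closed characteristics and the size of the set of aperiodic energy levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The almost existence theorem of Hofer, Zehnder and Struwe leaves room for a dense set of energy levels without periodic orbits. We prove that this cannot occur for smooth Hamiltonians. Periodic orbits exist on an \emph{open} set of levels of full measure, and on each of these levels their existence survives every $C^1$-small perturbation of the hypersurface. The exceptional regular values locally form a Beurling--Carleson set, so that even some countable sets of aperiodic levels are forbidden. The results hold in $\R^{2n}$, in Liouville domains whose symplectic homology vanishes with suitable local coefficients, and in the cotangent bundles covered by the theorem of Albers, Frauenfelder and Oancea.
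\end{abstract}

\section*{Introduction}

One of the oldest problems of Hamiltonian dynamics asks which energy levels of an autonomous system carry a periodic orbit. Some levels do not. Ginzburg~\cite{G97} and Herman~\cite{Herman} built smooth compact hypersurfaces without closed characteristics in $\R^{2n}$ for $2n\ge 6$, and Ginzburg and G\"urel~\cite{GG} built one of class $C^2$ in $\R^4$. In the positive direction, the \emph{almost existence theorem} of Hofer, Zehnder and Struwe~\cite{HZ87,Struwe,HZ} says that such \emph{aperiodic} levels of a proper Hamiltonian on $\R^{2n}$ correspond to a set of energies of measure zero. This theorem is the main dynamical reason for studying the Hofer--Zehnder capacity, and it has been carried over to many other phase spaces~\cite{MS,Schlenk,Contreras,Irie,AFO,FP,BK,BDHO}.

The conclusion in all these extensions is measure theoretic. It allows the aperiodic values to be dense, in which case they would be residual, since they form a $G_\delta$-set. It also does not say whether the orbits survive a perturbation. The question of how large the set of aperiodic values can be goes back to Ginzburg, see the surveys~\cite{G01,G05}. To our knowledge it was not known, even in $\R^{2n}$, whether this set can be dense. We show that it cannot, and that it obeys a quantitative restriction much stronger than having measure zero.

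Let $(W,\omega)$ be a compact connected symplectic manifold with nonempty boundary. A \emph{regular family} in $W$ consists of a smooth function $H:W\to\R$ and a compact interval $I$ of regular values such that
$$
\min H<\min I,\qquad \max I<\min\nolimits_{\p W}H .
$$
For $s\in I$ we define the \emph{persistent period} $\tau(s)\in(0,\infty]$ as the infimum of the numbers $N$ with the following property: every smooth function that is sufficiently $C^1$-close to $H$ has, on its level $s$, a contractible periodic orbit of period at most $N$. We denote by $\cper(W)$ the variant of the $\pi_1$-sensitive Hofer--Zehnder capacity in which one only forbids orbits of period exactly one, see Definition~\ref{def:cper}.

\medskip
\noindent{\bf Theorem.} {\it Assume that $\cper(W)<\infty$, and let $(H,I)$ be a regular family in $W$.
\begin{enumerate}
\item[(i)] The function $\tau$ is upper semicontinuous and $\int_I\tau(s)\,ds\le\cper(W)$.
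\item[(ii)] The set $E=\{s\in I:\tau(s)=\infty\}$, which contains all the aperiodic values, is closed, has measure zero, and satisfies
\begin{equation}\label{eq:BC}
\int_I\log^+\frac1{\dist(s,E)}\,ds<\infty .
\end{equation}
\end{enumerate}}

The assumption holds for compact domains in $\R^{2n}$. It also holds for every Liouville domain whose symplectic homology vanishes with coefficients in a rank one local system that is trivial on constant loops (Proposition~\ref{prop:finite}). Albers, Frauenfelder and Oancea~\cite{AFO} constructed such local systems for the disk cotangent bundle of every closed manifold $M$ satisfying their \emph{condition~(C)}: for some prime $\ell$ there is a nonzero $\pi_1(M)$-invariant homomorphism $\pi_2(M)\to\Z/\ell$. This is the case, for instance, if $\pi_2(M)\to H_2(M;\Z)$ is nonzero.

\medskip
\noindent{\bf Corollary.} {\it Let $H$ be smooth, proper and bounded from below, either on $\R^{2n}$ or on $T^*M$ with $M$ satisfying condition~(C). The range of $H$ contains an open set $U$ of full measure such that, for every $s\in U$, every hypersurface sufficiently $C^1$-close to $H^{-1}(s)$ carries a contractible closed characteristic. In particular, the aperiodic values of $H$ are nowhere dense.}
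\medskip

A relative version, Theorem~\ref{thm:main} below, applies to levels that enclose the zero section in the cotangent bundle of any closed manifold that is not simply connected.

Closed null sets satisfying~\eqref{eq:BC} are known as \emph{Beurling--Carleson sets}~\cite{Carleson}. The condition means that the lengths $\ell_j$ of the complementary intervals satisfy $\sum\ell_j\log(1/\ell_j)<\infty$, and it is inherited by closed subsets. For example, if $s_0$ is a regular value, then the levels $s_0+1/\log k$ cannot be aperiodic for all large $k$, because $\sum 1/(k\log k)$ diverges.

Two features of the statement cannot be improved. The set $E$ may be nonempty, by the examples above. Moreover, the $C^1$-topology cannot be replaced by the $C^0$-topology: for $2n\ge6$, the plugs of~\cite{G97,Herman} destroy the closed characteristics of any irrational ellipsoid by a $C^0$-small deformation. On the other hand, we do not know whether~\eqref{eq:BC} is optimal, see~\S\ref{sec:further}.

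The proof takes place in the plane with coordinates (energy, period). Let $P$ be the set of points that are realized by periodic orbits of $H$. Following Hofer and Zehnder~\cite{HZ}, we test the capacity on functions $f\circ H$. In the classical argument the graph of $|f'|$ stays \emph{below} $P$. Here it is allowed to pass \emph{above} $P$. It climbs to a large height $T$ through an aperiodic level, travels horizontally, and descends through another aperiodic level. For this to work, the horizontal line at height $T$ must meet $P$ in a very small set. This is guaranteed by Proposition~\ref{prop:area}, which shows that the $\eps$-neighbourhood of the part of $P$ below height $N$ has area at most $e^{CN}\eps^{1/4}$. Heights of order $\log(1/\eps)$ are therefore available at scale $\eps$, and this is the origin of the logarithm in~\eqref{eq:BC}.

That $P$ has measure zero is a relative of the familiar Sard-type statements for action spectra and for Lagrangian sets defined by generating families. To make it quantitative we use Yomdin's method of polynomial approximation~\cite{Y83,Y87}. The bounds on $\cper$ are obtained by arguments due to Hofer--Zehnder~\cite{HZ}, Viterbo~\cite{Viterbo}, Schwarz~\cite{Schwarz}, Irie~\cite{Irie} and Weber~\cite{Weber}.

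\medskip
\noindent{\bf Convention.} A periodic orbit of period $T>0$ is a nonconstant solution $\R/T\Z\to W$ of Hamilton's equation. The period need not be minimal. We write $|A|$ for the Lebesgue measure of $A\subset\R$, and we set $\dist(s,\emptyset)=\infty$.

\section{The set of energies and periods}\label{sec:P}

In this section $(H,I)$ is a regular family in $W^{2n}$, and no assumption is made on capacities. We denote the flow of $X_H$ by $\phi^T$ and set
$$
P=\{(H(z),T)\,:\,z\in H^{-1}(I),\ T\ge0,\ \phi^T(z)=z\}\subset\R^2 .
$$
This is a closed set. Its horizontal slices are the compact sets
$$
P_T=\{s\in I:(s,T)\in P\}.
$$

\subsection{Preliminaries on parametrizations}

We use the \emph{Yomdin--Gromov algebraic lemma}~\cite{Y87,Gromov,Burguet} in the following form. A semialgebraic subset of $[0,1]^d$ of dimension at most $2$ is the union of the images of finitely many $C^2$-maps $(0,1)^2\to\R^d$ whose first and second partial derivatives are bounded by $1$. The number of maps is bounded in terms of $d$ and of the number and the degrees of the polynomials that define the set. (Charts of smaller dimension are included by adding dummy variables.)

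\begin{lemma}\label{lem:charts}
Given $d,m,r$, there is an integer $L$ with the following property. Let $q:\R^d\to\R^m$ and $\Psi:\R^d\to\R^2$ be polynomial maps of degree less than $r$, let $\eps>0$, and put
$$
A=\{x\in[0,1]^d:|q(x)|\le\eps\}.
$$
Then there are at most $L$ maps $\psi_j:(0,1)^2\to A$ of class $C^2$, with first and second partial derivatives bounded by $1$, such that $\Psi(A)$ is the union of the images of the maps $\Psi\circ\psi_j$.
\end{lemma}

\begin{proof}
The fibers of $\Psi|_A$ are compact. Let $B\subset A$ consist of the lexicographically smallest point of each nonempty fiber. By the Tarski--Seidenberg theorem, $B$ is semialgebraic, and it is defined by polynomials whose number and degrees are bounded in terms of $d,m,r$. The map $\Psi$ is a bijection from $B$ onto $\Psi(A)\subset\R^2$, so that $\dim B\le2$. We apply the algebraic lemma to $B$.
\end{proof}

\begin{lemma}\label{lem:calculus}
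Let $0<\eps\le1$, and let $F:(0,1)^2\to\R^m$ be a $C^2$-map whose first and second partial derivatives are bounded by $\Lambda$. The following estimates hold, with implied constants depending only on $\Lambda$ and $m$.
\begin{enumerate}
\item[(a)] If $|F|\le2\eps$, then $|dF|=O(\sqrt\eps)$.
\item[(b)] If $m=2$ and $|\det dF|\le\Lambda\sqrt\eps$, then the closed $3\eps$-neighbourhood of the image of $F$ has area $O(\sqrt\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $x\in(0,1)^2$ and let $e_i$ be a coordinate vector. For one of the two choices $h=\pm\sqrt\eps/3$, the point $x+he_i$ lies in the square. Taylor's formula gives $|h\,\p_iF(x)|\le4\eps+O(h^2)$.

(b) Divide the square into at most $4/\eps$ equal squares of side at most $\sqrt\eps$. On each of them, $F$ differs by $O(\eps)$ from its affine approximation at the center. The image of the affine approximation is a possibly degenerate parallelogram of perimeter $O(\eps^{1/2})$ and area $O(\eps^{3/2})$. An $O(\eps)$-neighbourhood of such a parallelogram has area $O(\eps^{3/2})$. Summing over the small squares proves the claim.
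\end{proof}

\subsection{The area estimate}

\begin{proposition}\label{prop:area}
There is a constant $C\ge1$, depending only on $(W,\omega,H,I)$, such that for all $N\ge1$ and all $0<\eps\le1$, the closed $\eps$-neighbourhood of $P\cap(I\times[0,N])$ in $\R^2$ has area at most $e^{CN}\eps^{1/4}$.
\end{proposition}

\begin{proof}
Put $d=2n+1$ and $r=4d$. All constants in this proof are independent of $N$ and $\eps$.

\emph{Step 1: the symplectic identity.} Choose $s_1$ with $\max I<s_1<\min_{\p W}H$. The set $V=\{H\le s_1\}$ is compact, invariant under the flow, and disjoint from $\p W$. Embed $W$ in some $\R^m$. Extend $\omega$ to a compactly supported $2$-form $\Omega$ on $\R^m$, and extend $X_H|_V$ to a compactly supported vector field.

Cover $H^{-1}(I)$ by finitely many coordinate cubes $\theta:[0,1]^{2n}\to V$. It suffices to treat one of them. On $[0,1]^{2n}\times[0,N]$ we consider the maps
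$$
\alpha(x,T)=\theta(x),\qquad \beta(x,T)=\phi^T(\theta(x)),\qquad \Phi(x,T)=\big(H(\theta(x)),T\big).
$$
The part of $P$ that we have to estimate is contained in $\Phi(\{\alpha=\beta\})$. The flow preserves $\omega$ and $H$, and $\iota_{X_H}\omega=\pm dH$. Hence
\begin{equation}\label{eq:identity}
\beta^*\Omega-\alpha^*\Omega=\pm\,\Phi^*(ds\wedge dT).
\end{equation}

\emph{Step 2: polynomial approximation.} Apply Gronwall's inequality successively to the variational equations of orders $1,\dots,r$. It gives a constant $C_0$ such that all partial derivatives of $\alpha,\beta,\Phi$ of these orders are bounded by $e^{C_0N}$.

Let $\rho=e^{-C_1N}\eps^{1/r}$, with $C_1$ to be chosen. Divide $[0,1]^{2n}\times[0,N]$ into boxes with sides at most $\rho$. Since $d/r=1/4$, this can be done with at most
\begin{equation}\label{eq:boxes}
N(2/\rho)^d\le e^{C_2N}\eps^{-1/4}
\end{equation}
boxes. Fix one box and identify it affinely with $[0,1]^d$. In the new coordinates, the derivatives of $\alpha,\beta,\Phi$ of order $k\in\{1,\dots,r\}$ are bounded by $e^{C_0N}\rho^k$. If $C_1$ is large enough, then the first and second partial derivatives are bounded by $1$, and the Taylor polynomials $q$ of $\beta-\alpha$ and $\Psi$ of $\Phi$, of degree $r-1$, satisfy
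\begin{equation}\label{eq:taylor}
|q-(\beta-\alpha)|\le\eps,\qquad|\Psi-\Phi|\le\eps\qquad\text{on }[0,1]^d .
\end{equation}
Consequently the set $A=\{|q|\le\eps\}$ contains $\{\alpha=\beta\}$, and $|\beta-\alpha|\le2\eps$ on $A$.

\emph{Step 3: the contribution of one box.} Let $\psi:(0,1)^2\to A$ be one of the maps provided by Lemma~\ref{lem:charts}. The maps $\alpha\circ\psi$, $\beta\circ\psi$ and $\Phi\circ\psi$ have uniformly bounded first and second derivatives. Lemma~\ref{lem:calculus}(a), applied to $(\beta-\alpha)\circ\psi$, gives
$$
|d(\beta\circ\psi)-d(\alpha\circ\psi)|=O(\sqrt\eps).
$$
The coefficients of $\Omega$ are bounded and Lipschitz, so that
$$
(\beta\circ\psi)^*\Omega-(\alpha\circ\psi)^*\Omega=O(\sqrt\eps).
$$
By~\eqref{eq:identity}, this says that $\det d(\Phi\circ\psi)=O(\sqrt\eps)$. Lemma~\ref{lem:calculus}(b) now shows that the $3\eps$-neighbourhood of the image of $\Phi\circ\psi$ has area $O(\sqrt\eps)$.

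For every $x\in A$ there is a point $y$ in the image of one of the maps $\psi$ with $\Psi(y)=\Psi(x)$. By~\eqref{eq:taylor} we have $|\Phi(x)-\Phi(y)|\le2\eps$. The $\eps$-neighbourhood of $\Phi(A)$ is therefore covered by at most $L$ sets of area $O(\sqrt\eps)$. Multiplying by the number of boxes~\eqref{eq:boxes} proves the proposition.
\end{proof}

Letting $\eps\to0$ shows that $P$ has area zero. Fubini's theorem then gives the following.

\begin{corollary}\label{cor:slices}
For almost every $T>0$, the compact set $P_T$ has measure zero. \hfill$\square$
\end{corollary}

Exceptional values of $T$ do occur. For $H(z)=\pi|z|^2$ on $\C^n$, we have $P_T=I$ whenever $T$ is an integer.

\section{Persistence of periodic orbits and applications}

\subsection{The period-one capacity}

As in~\cite{AFO}, a smooth function $K:W\to[0,\infty)$ is called \emph{simple} if it has compact support in the interior of $W$, attains its maximum on a nonempty open set, and has no critical values other than $0$ and $\max K$. Let $Z\subset W$ be a compact set, possibly empty. Let $\cC$ be a set of free homotopy classes of loops in $W$ that is invariant under reversal of orientation. An orbit whose class belongs to $\cC$ is called a \emph{$\cC$-orbit}.

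\begin{definition}\label{def:cper}
The \emph{period-one capacity} $\cper(W,Z;\cC)$ is the supremum of $\max K$ over all simple functions $K$ that equal $\max K$ near $Z$ and have no $\cC$-orbit of period $1$. If $Z$ is empty and $\cC$ consists of the trivial class, we write $\cper(W)$.
\end{definition}

The $\pi_1$-sensitive Hofer--Zehnder capacity forbids all periods in $(0,1]$, so it is at most $\cper(W)$. The standard arguments that bound it also bound $\cper$. We record three cases.

For the third one, let $W$ be a Liouville domain and let $\cL$ be a rank one complex local system on the space of contractible loops that is trivial on the constant loops. If $SH^0_*(W;\cL)=0$, then $\mu(W,\cL)<\infty$ denotes the infimum of the numbers $a$ such that the fundamental class of $(W,\p W)$ vanishes in the truncated group $SH_*^{(-\infty,a),0}(W;\cL)$, see~\cite[\S2.1]{AFO}.

\begin{proposition}\label{prop:finite}
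\begin{enumerate}
\item[(a)] If $W$ is a ball of radius $R$ in $\R^{2n}$, then $\cper(W)\le\pi R^2$.
\item[(b)] Let $M$ be a closed Riemannian manifold, let $\gamma$ be a nontrivial free homotopy class, and let $\ell_\gamma$ be the least length of a loop in that class. Then $\cper(D^*M,M;\{\gamma,\gamma^{-1}\})\le\ell_\gamma$.
\item[(c)] If $W$ is a Liouville domain with $SH^0_*(W;\cL)=0$ for some $\cL$ as above, then $\cper(W)\le\mu(W,\cL)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Hofer and Zehnder~\cite[Chapter~3, Theorem~2]{HZ} prove that a Hamiltonian of this kind on a cylinder of radius $R$, with oscillation larger than $\pi R^2$, has a nonconstant orbit of period exactly $1$.

(b) Weber~\cite[Theorem~A]{Weber} proves that a compactly supported Hamiltonian on the open unit disk bundle which is at most $-\ell_\gamma$ on the zero section has a $1$-periodic orbit in the class $\gamma$. We apply this to $-K$.

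(c) This is a variant of Irie's argument~\cite[\S3]{Irie}. We use Floer homology $FH$ of contractible orbits with coefficients in $\cL$, defined by a small perturbation for degenerate Hamiltonians. The action of a loop $x$ for a Hamiltonian $G$ is $\int x^*\lambda-\int G\,dt$. It is decreased by the differential and by the continuation maps associated to inequalities $G\le G'$. We denote by $FH^{>b}$ the homology of the quotient complex generated by the orbits of action larger than $b$.

Suppose that $K$ is simple, has no contractible orbit of period $1$, and satisfies $\max K>\mu(W,\cL)$. Choose
$$
\mu(W,\cL)<a<b<\max K,
$$
where $a$ is not the period of a Reeb orbit on $\p W$. Let $h$ be a function on the completion of $W$ that vanishes on $W$, is convex in the radial coordinate $\varrho\ge1$, and is linear of slope $a$ for $\varrho\ge1+\delta$. The actions $\varrho h'-h$ of its orbits lie in $[0,a(1+\delta)]$, and we take $\delta$ so small that $a(1+\delta)<b$. Let $h_0$ be a positive multiple of $h$ whose slope is smaller than $a$ and than all Reeb periods. Denote by
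$$
u\in FH(h_0-K)\cong H_{*+n}(W,\p W;\C)
$$
the fundamental class, and consider the commutative diagram
$$
\begin{array}{ccc}
FH(h_0-K)&\longrightarrow&FH(h-K)\\
\downarrow&&\downarrow\\
FH^{>b}(h_0-K)&\longrightarrow&FH^{>b}(h-K).
\end{array}
$$

The top arrow sends $u$ to zero. Indeed, a compactly supported change of the Hamiltonian does not affect the total Floer homology, and $FH(h)\cong SH^{(-\infty,a),0}_*(W;\cL)$.

The bottom arrow is an isomorphism. The generators of both complexes lie near $\{K=\max K\}$. By the maximum principle, the Floer and continuation trajectories between them stay in $W$, where the two Hamiltonians agree.

We claim that the left arrow does not send $u$ to zero, which is a contradiction. Choose a nonzero $C^2$-small simple function $K_0\le K$, and a number $0<b_0<\min(b,\max K_0)$. The only actions of $h_0-K$ are $0$ and $\max K$, so $FH^{>b}(h_0-K)=FH^{>b_0}(h_0-K)$. Since $\cL$ is trivial on constant loops, continuation maps this group to
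$$
FH^{>b_0}(h_0-K_0)\cong H_{*+n}(W,\{K_0\le b_0\};\C).
$$
It takes the image of $u$ to the relative fundamental class, which is nonzero. This proves the claim.
\end{proof}

\subsection{The persistent period}

From now on, $(H,I)$ is a regular family, $Z$ is contained in $\{H<\min I\}$, and
$$
c=\cper(W,Z;\cC)<\infty .
$$

\begin{definition}
For $s\in I$, let $\tau(s)\in(0,\infty]$ be the infimum of the numbers $N$ for which there exists $\eps>0$ such that every smooth $G:W\to\R$ with $\|G-H\|_{C^1}<\eps$ has a $\cC$-orbit of period at most $N$ on $G^{-1}(s)$.
\end{definition}

If the pair $(N,\eps)$ works for $s$, then $(N,\eps/2)$ works for every $s'$ with $|s'-s|<\eps/2$, as one sees by adding a constant to $G$. Hence $\tau$ is upper semicontinuous, and $E=\{\tau=\infty\}$ is closed.

We shall need two compactness statements.

\begin{lemma}\label{lem:compact}
\begin{enumerate}
\item[(a)] Let $T>0$, and let $J\subset I$ be a compact set disjoint from $P_T$. If $G$ is sufficiently $C^1$-close to $H$, then $G$ has no orbit of period $T$ with energy in $J$.
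\item[(b)] Let $(G,I)$ be a regular family. The periods of the orbits of $G$ with energy in $I$ are bounded below by a positive number. For every $T$, the set of energies in $I$ that carry a $\cC$-orbit of $G$ of period at most $T$ is closed.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that $G_k\to H$ in $C^1$ and that $x_k$ is an orbit of $G_k$ of period $T$ with energy in $J$. The vector fields $X_{G_k}$ converge uniformly to $X_H$. By the Arzel\`a--Ascoli theorem, a subsequence of $x_k$ converges to a $T$-periodic solution of $\dot x=X_H(x)$ with energy in $J$. This contradicts $J\cap P_T=\emptyset$.

(b) The first assertion follows by covering the compact set $G^{-1}(I)$, on which $X_G$ does not vanish, by finitely many flow boxes. A sequence of $\cC$-orbits of period at most $T$ therefore has a subsequence that converges to an orbit of positive period. The limit has the same free homotopy class as the late terms of the subsequence.
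\end{proof}

The next proposition is the only place where the capacity is used. Observe that it puts no condition on the orbits of period less than $T_i$ with energy in the interior of $J_i$.

\begin{proposition}\label{prop:stairs}
Let $J_i=[a_i,b_i]\subset I$, $1\le i\le k$, be intervals of positive length with pairwise disjoint interiors. Let $T_i>0$ be numbers such that
$$
J_i\cap P_{T_i}=\emptyset,\qquad \tau(a_i)>T_i,\qquad\tau(b_i)>T_i .
$$
Then $\sum_iT_i|J_i|\le c$.
\end{proposition}

\begin{proof}
\emph{Step 1: removing the short orbits at the endpoints.} For each endpoint $e$ of one of the intervals, let $T_e$ be the largest $T_i$ with $e\in\p J_i$. Since $\tau(e)>T_e$, there is a sequence $H_{e,\nu}\to H$ in $C^1$ such that $H_{e,\nu}$ has no $\cC$-orbit of period at most $T_e$ on its level $e$. Choose cutoff functions $\chi_e:\R\to[0,1]$ with disjoint supports such that $\chi_e=1$ near $e$, and set
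$$
G_\nu=H+\sum_e(\chi_e\circ H)\,(H_{e,\nu}-H).
$$
Then $G_\nu\to H$ in $C^1$. For large $\nu$, the function $G=G_\nu$ has the following properties.
\begin{enumerate}
\item[(1)] The pair $(G,I)$ is a regular family, and $Z\subset\{G<\min I\}$.
\item[(2)] $G$ has no orbit of period $T_i$ with energy in $J_i$. This is Lemma~\ref{lem:compact}(a).
\item[(3)] $G$ has no $\cC$-orbit of period at most $T_e$ on $G^{-1}(e)$. Indeed, $\chi_e\circ H=1$ near this level, so that $G=H_{e,\nu}$ there.
\end{enumerate}
We fix such a function $G$. By Lemma~\ref{lem:compact}(b), there is $\delta>0$ such that all orbits of $G$ with energy in $I$ have period larger than $\delta$. By the same lemma, for all sufficiently small $\eta>0$ we also have:
\begin{enumerate}
\item[(4)] $G$ has no $\cC$-orbit of period at most $T_e$ with energy in $I\cap[e-\eta,e+\eta]$.
\end{enumerate}

\emph{Step 2: the test function.} Take $2\eta<\min_i|J_i|$. Choose a smooth function $g:\R\to[0,\infty)$ that is positive exactly on the interior of $I$ and satisfies
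$$
g=T_i\ \text{ on }[a_i+\eta,b_i-\eta],\qquad g\le T_i\ \text{ on }J_i,\qquad g\le\delta\ \text{ outside }\textstyle\bigcup_iJ_i .
$$
Define
$$
K(z)=\int_{G(z)}^\infty g(s)\,ds .
$$
By (1), the function $K$ vanishes near $\p W$, and it equals its maximum on the nonempty open set $\{G<\min I\}\supset Z$. Where $G$ takes values in the interior of $I$, we have $dK=-g(G)\,dG\ne0$. Thus $K$ is simple.

Since $X_K=-g(G)X_G$, a $\cC$-orbit of $K$ of period $1$ on $G^{-1}(s)$ gives, after reversing and rescaling time, a $\cC$-orbit of $G$ of period $g(s)$. If $s\in[a_i+\eta,b_i-\eta]$, this is excluded by~(2). If $s$ is in the remaining part of $J_i$, it is excluded by~(4). If $s$ lies in none of the intervals, it is excluded by the choice of $\delta$. Hence $K$ has no $\cC$-orbit of period $1$, and
$$
c\ge\max K=\int_I g\ge\sum_iT_i\,(|J_i|-2\eta).
$$
We conclude by letting $\eta\to0$.
\end{proof}

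\subsection{The size of the exceptional set}

\begin{theorem}\label{thm:main}
Let $(H,I)$ be a regular family in $W$, let $Z\subset\{H<\min I\}$, and assume that $c=\cper(W,Z;\cC)$ is finite. Then
$$
\int_I\tau(s)\,ds\le c .
$$
Moreover, the closed set $E=\{\tau=\infty\}$ has measure zero and satisfies~\eqref{eq:BC}.
\end{theorem}

\begin{proof}
\emph{The integral inequality.} Let $\Theta$ be the set of $T>0$ with $|P_T|=0$. It is dense in $(0,\infty)$ by Corollary~\ref{cor:slices}. We approximate $\tau$ from below by measurable functions with finitely many values in $\Theta\cup\{0\}$, and we use the inner regularity of Lebesgue measure. This shows that $\int_I\tau$ is the supremum of the sums $\sum_jT_j|F_j|$ over all finite families of numbers $T_j\in\Theta$ and pairwise disjoint compact sets
$$
F_j\subset\{\tau>T_j\}\setminus P_{T_j}.
$$

Fix such a family. Divide $I$ into closed intervals so short that each of them meets at most one of the sets $F_j$, and that none of them meets both $F_j$ and $P_{T_j}$. Whenever one of these intervals meets $F_j$ in more than one point, we take the convex hull of the intersection and assign the number $T_j$ to it. The resulting intervals have disjoint interiors. Those labelled $T_j$ have their endpoints in $F_j$, avoid $P_{T_j}$, and cover $F_j$ up to a finite set. Proposition~\ref{prop:stairs} gives $\sum_jT_j|F_j|\le c$. This proves the inequality, and with it $|E|=0$.

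\emph{The Beurling--Carleson condition.} We may assume that $E$ is nonempty. Call a bounded component of $\R\setminus E$ a \emph{gap}. The two endpoints of a gap belong to $E$. A gap of length $\ell$ contributes at most $\ell\,(1+\log^+(2/\ell))$ to the integral~\eqref{eq:BC}, and the parts of $I$ outside $[\min E,\max E]$ contribute a finite amount. Let $\mathcal G_k$ be the finite set of gaps with length in $(e^{-k-1},e^{-k}]$, and let $\lambda_k$ be their total length. Since $|E|=0$, it suffices to prove that
$$
\sum_{k\ge16C}k\,\lambda_k<\infty ,
$$
where $C$ is the constant of Proposition~\ref{prop:area}.

For $k\ge16C$ put $N_k=k/(8C)\ge2$, and let $U_k$ be the closed $e^{-k}$-neighbourhood of $P\cap(I\times[0,N_k])$. By Proposition~\ref{prop:area}, the area of $U_k$ is at most
$$
e^{CN_k}e^{-k/4}=e^{-k/8}.
$$
The interval $[N_k/2,N_k]$ has length at least $1$. By Fubini's theorem it contains a number $T_k$ such that the slice $S_k=\{s:(s,T_k)\in U_k\}$ satisfies $|S_k|\le e^{-k/8}$.

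Call a gap in $\mathcal G_k$ \emph{bad} if its closure meets $P_{T_k}$, and \emph{good} otherwise. A bad gap has length at most $e^{-k}$, so it is contained in $S_k$. The bad gaps in $\mathcal G_k$ therefore have total length at most $e^{-k/8}$.

Since $\tau=\infty$ at the endpoints of all gaps, Proposition~\ref{prop:stairs} applies to the closures of any finite collection of good gaps, where those in $\mathcal G_k$ are labelled by $T_k\ge k/(16C)$. If $\lambda_k'$ denotes the total length of the good gaps in $\mathcal G_k$, we obtain $\sum_k k\lambda_k'\le16Cc$. Altogether,
$$
\sum_{k\ge16C}k\,\lambda_k\le16Cc+\sum_{k\ge1}k\,e^{-k/8}<\infty .\qedhere
$$
\end{proof}

The Theorem of the Introduction is the case where $Z$ is empty and $\cC$ consists of the trivial class.

\begin{proof}[Proof of the Corollary]
By Sard's theorem and properness, the regular values in the range of $H$ form an open set of full measure in that range. It is covered by the interiors of countably many compact intervals $I$ of regular values. For each of them, $(H,I)$ is a regular family in a sufficiently large ball, respectively in a sufficiently large disk bundle, which we denote by $W$.

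In the first case, $\cper(W)$ is finite by Proposition~\ref{prop:finite}(a). In the second case, \cite[Theorem~2]{AFO} provides a local system $\cL$, trivial on constant loops, with $SH^0_*(W;\cL)=0$, and Proposition~\ref{prop:finite}(c) applies. Let $U$ be the union of the open sets $\operatorname{int}I\setminus E$ over all the intervals $I$. It has full measure by Theorem~\ref{thm:main}.

Let $s\in U$, and identify a neighbourhood of $Y=H^{-1}(s)$ with $Y\times(s-\delta,s+\delta)$ so that $H$ is the second coordinate. A hypersurface that is $C^1$-close to $Y$ is the graph of $s+v$ for a $C^1$-small function $v:Y\to\R$. Fix a cutoff function $\chi$ supported in $(s-\delta,s+\delta)$ and equal to $1$ near $s$. The hypersurface is then the level $s$ of $G=H-\chi(H)v$, which is $C^1$-close to $H$. Since $\tau(s)<\infty$, it carries a contractible closed characteristic.
\end{proof}

In the same way, Proposition~\ref{prop:finite}(b) and Theorem~\ref{thm:main} give a statement which includes the aspherical manifolds.

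\begin{corollary}
Let $M$ be a closed manifold and $\gamma$ a nontrivial free homotopy class of loops in $M$. Let $H:T^*M\to\R$ be smooth, proper and bounded from below, and let $I$ be a compact interval of regular values with $\min I>\max_MH$. There is a Beurling--Carleson set $E\subset I$ such that, for every $s\in I\setminus E$, every hypersurface sufficiently $C^1$-close to $H^{-1}(s)$ carries a possibly iterated closed characteristic in the class $\gamma^{\pm1}$. \hfill$\square$
\end{corollary}

\begin{remark}
Suppose that the levels of $H$ form a stable tubular neighbourhood, so that the flow is the same on all of them. Then $P_T$ is either empty or equal to $I$, and by Corollary~\ref{cor:slices} it is empty for almost every $T$. Proposition~\ref{prop:stairs} shows that $E$ has at most one point in this case.
\end{remark}

\section{Further directions}\label{sec:further}

We close with some questions that our method leaves open.

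\begin{enumerate}
\item Which Beurling--Carleson sets occur as sets of aperiodic values in $\R^{2n}$? We have no example in which aperiodic values accumulate at a regular value. Thus~\eqref{eq:BC} may be far from optimal.
\item Proposition~\ref{prop:area} uses many derivatives of $H$, whereas almost existence holds for Hamiltonians of class $C^2$. Can a $C^2$-Hamiltonian have a dense set of aperiodic values?
\item Does finiteness of the Hofer--Zehnder capacity itself imply the conclusion of Theorem~\ref{thm:main}? Our test functions may have orbits of period less than one, so the proof needs $\cper$. Our results do not bear on the finiteness of either capacity in the cases where it is open, such as disk cotangent bundles of orientable hyperbolic surfaces~\cite{BS}.
\item Proposition~\ref{prop:area} holds for every regular family. It should be possible to combine it with the minimax arguments for the free period action functional, and to strengthen in the same way Contreras' almost existence theorem for Tonelli Lagrangians~\cite{Contreras}.
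\end{enumerate}

\end{document}
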